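\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,booktabs,algorithm,algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\ind}{\mathbb{I}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\sgn}{sign}

\begin{document}

\title{\bf Complexity of Adaptive Data Analysis\\ Against Balanced Adversaries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A sample that is reused to answer adaptively chosen queries eventually stops giving valid answers. The classical proofs of this fact rely on an analyst who secretly knows the distribution. In the \emph{balanced}, or Bayesian, model the analyst has no such knowledge, and lower bounds have been known only for restricted mechanisms or under public-key assumptions. We prove an unconditional lower bound in this model. There are a known prior and a known deterministic analyst against which every mechanism needs $\Omega(\min\{\sqrt{kd}/\alpha,\,k/\alpha^2\})$ observations to answer $k$ queries of dimension $d$ to accuracy $\alpha$. For scalar queries and small fixed $\alpha$, the sample complexity is therefore $\widetilde\Theta(\sqrt k)$, as in the classical model. In high dimension it is $\widetilde\Theta(k/\alpha^2)$, even when the analyst is gradient descent on a convex Lipschitz loss. For $k=\alpha^{-2}$ gradients this raises the known bounds $\Omega(\alpha^{-3})$ and $\widetilde\Omega(\alpha^{-2.5})$ to $\Omega(\alpha^{-4})$. Our analyst alternates a \emph{model update} with a \emph{candidate evaluation} on common random numbers. The resulting balance condition takes the place of secret knowledge.
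\end{abstract}

\section{Introduction}
We consider the problem of estimating a sequence of expectations
\begin{equation}\label{eq:problem}
P(q_j):=\int_\Xi q_j(\xi)\,P(\mathrm d\xi),\qquad j=1,\ldots,k,
\end{equation}
where $P$ is an unknown distribution on a finite set $\Xi$. A \emph{mechanism} holds iid observations $\xi_1,\ldots,\xi_n$ from $P$. An \emph{analyst} submits the queries $q_j$ one at a time, and sees the mechanism's estimate $\bm a_j$ of $P(q_j)$ before choosing $q_{j+1}$. The central question of \emph{adaptive data analysis}~\cite{dwork} is how large $n$ must be for all $k$ estimates to be accurate. We work under two standing assumptions.

\begin{assumption}[Bounded Queries]
Each query maps $\Xi$ into the Euclidean unit ball of $\R^d$.
\end{assumption}

\begin{assumption}[Balanced Adversary]\label{as:balanced}
The distribution $P$ is drawn from a prior $\Pi$. The analyst's only information about $P$ consists of $\Pi$ and the answers received so far. The mechanism knows $\Pi$ and the analyst's algorithm, sees each observation in full, and has unlimited computing power.
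\end{assumption}

Two versions of~\eqref{eq:problem} interest us. In the \emph{scalar} version $d=1$, and the queries are ordinary statistical queries. In the \emph{vector} version $d$ is unrestricted. Its main example is an optimization algorithm that asks for the expected gradient of a loss at each iterate.

\subsection{Common Random Numbers}
A mechanism can use the same observations for every query, or it can split them into $k$ equal blocks $\mathcal I_1,\ldots,\mathcal I_k$:
\begin{align}
\bm a_j&=\frac1n\sum_{i=1}^n q_j(\xi_i),\tag{CRN}\\
\bm a_j&=\frac kn\sum_{i\in\mathcal I_j}q_j(\xi_i).\tag{no-CRN}
\end{align}
The second option is safe but costly. By McDiarmid's inequality and a union bound, it achieves accuracy $\alpha$ with $O(k\log(2k)/\alpha^2)$ observations in every dimension. The first option treats the sample as common random numbers (CRN), and it can overfit because later queries depend on the sample. Adding noise delays the overfitting: $\widetilde O(\sqrt k/\alpha^2)$ observations suffice for scalar queries, even without Assumption~\ref{as:balanced}~\cite{bassily}.

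Ha, Shashaani and Pasupathy~\cite{ha} study CRN \emph{within} an iteration of a stochastic trust-region method. Their iterations contain a model update (MU) step and a candidate evaluation (CE) step. Their analysis turns on a \emph{balance condition}, which bounds the error in the \emph{difference} between the candidate and the incumbent in terms of the trust-region radius. When both are evaluated on the same random element, this difference can be controlled far more cheaply than its two terms. Our analyst maintains a similar condition to keep track of a distribution that it does not know.

\subsection{Questions Posed}
Hardt and Ullman~\cite{hardt} and Steinke and Ullman~\cite{steinke} showed that in general only $O(n^2)$ scalar queries can be answered; see~\cite{lyu} for later developments. Their analyst knows $P$. It uses this knowledge to identify the sampled observations, and then to ask queries on which those observations carry no information. A real analyst who knew $P$ would have no reason to ask.

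Elder~\cite{elder} introduced the Bayesian model to remove this asymmetry. He showed that a large family of mechanisms needs about $k^{1/4}$ observations, and left the general case open. Nissim, Stemmer and Tsfadia~\cite{nst} obtained the order $\sqrt k$ against computationally bounded mechanisms under public-key assumptions. They also showed that balanced attacks with the structure of the earlier ones imply key agreement, so that such attacks cannot yield an unconditional bound.

For vector queries, Livni~\cite{livni} asked how many observations are needed to estimate $\alpha^{-2}$ gradients of a convex loss to accuracy $\alpha$. He proved a lower bound of $\Omega(\alpha^{-3})$ for a general analyst, and of $\widetilde\Omega(\alpha^{-2.5})$ for gradient descent under further assumptions on the mechanism. The option (no-CRN) uses $\widetilde O(\alpha^{-4})$. Two questions thus remain.
\begin{enumerate}
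\item[Q.1] Can an unbounded mechanism answer substantially more than $n^2$ scalar queries from a balanced adversary?
\item[Q.2] Can any reuse of observations improve substantially on (no-CRN) for vector queries, at least when the analyst is gradient descent?
\end{enumerate}

\subsection{Summary of Insight and Results}
The answer to both questions is no.

\subsubsection{Sample Reuse, Knowledge, and Query Dimension}
Table~\ref{tab:summary} compares Theorems~\ref{thm:queries} and~\ref{thm:gd} with earlier work.

\begin{table}[h]
\centering\small
\caption{Observations needed for $k$ answers of accuracy $\alpha$. The earlier bounds in the first two rows are for fixed $\alpha$. The last two rows take $k=\alpha^{-2}$. Every new bound holds under Assumption~\ref{as:balanced}, for all mechanisms.}\label{tab:summary}
\medskip
\begin{tabular}{llcc}
\toprule
Queries & Earlier lower bound & New bound & Upper bound\\
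\midrule
Scalar & $\widetilde\Omega(k^{1/4})$, a family of mechanisms~\cite{elder} & $\Omega(\sqrt k/\alpha)$ & $\widetilde O(\sqrt k/\alpha^2)$\\
 & $\widetilde\Omega(\sqrt k)$, public-key assumptions~\cite{nst} & & \\
Vector & $\Omega(\alpha^{-3})$, general analyst~\cite{livni} & $\Omega(\alpha^{-4})$ & $\widetilde O(\alpha^{-4})$\\
Gradient descent & $\widetilde\Omega(\alpha^{-2.5})$, restricted mechanisms~\cite{livni} & $\Omega(\alpha^{-4})$ & $\widetilde O(\alpha^{-4})$\\
\bottomrule
\end{tabular}
\end{table}

Three features deserve mention.
\begin{enumerate}
\item[(a)] Our analyst is deterministic. The mechanism can compute in advance every query that any sequence of answers would lead to, and it still fails.
\item[(b)] The analyst never identifies a sampled observation, and never knows anything that the mechanism does not. This is how the attack avoids the barrier in~\cite{nst}.
\item[(c)] As in~\cite{bassily}, we require all $k$ answers to be accurate. Some earlier lower bounds also tolerate a fraction of inaccurate answers, and we do not treat that variant.
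\end{enumerate}

\subsubsection{Analysis}
The classical attack needs $P$ for two purposes, and we replace each in turn.
\begin{enumerate}
\item[(a)] \emph{Measuring overfitting.} An observation that has influenced the answers scores higher on them than the population does. To see this excess one needs the population's cumulative score, to an accuracy much finer than the sum of the errors in the individual answers. Our CE step compares the entire cumulative score with a running baseline, on one common observation. A single coarse answer per iteration then keeps the baseline within a fixed radius of the truth (Theorem~\ref{thm:balance}).
\item[(b)] \emph{Hiding later queries.} Each observation has a separate entry for every possible history of the interaction. The entry is blank if, along that history, the observation's own score has strayed from the baseline. An observation is therefore uninformative exactly on the histories that overfit it, and nobody needs to know which observation it is.
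\end{enumerate}
The MU/CE structure and the balance condition resemble, and are named after, those of~\cite{ha}. The score, and the identity~\eqref{eq:posterior} behind it, come from fingerprinting~\cite{tardos,bun,dssuv}. Discarding observations one after another is the strategy of~\cite{hardt,steinke}. Keeping a separate secret for each excluded group is familiar from broadcast encryption~\cite{fiat}. Encoding a computation in the pieces of a convex loss follows~\cite{feldman,amir,livni}.

\subsection{Paper Organization}
Section~\ref{sec:prelim} collects definitions and two facts about the Dirichlet distribution. Section~\ref{sec:adversary} describes the adversary and proves the balance condition. Section~\ref{sec:exhaust} shows that a small sample cannot sustain the interaction, and Section~\ref{sec:complexity} derives the complexity bounds.

\section{Preliminaries}\label{sec:prelim}

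\subsection{Notation and Terminology}
Vectors are in bold, $\|\cdot\|$ is the Euclidean norm, and $\bm e^x$ is the $x$-th unit vector. We write $[K]=\{1,\ldots,K\}$ and $\bm u=(1/K,\ldots,1/K)\in\R^K$. The function $\sgn$ acts entrywise, with $\sgn(0)=1$. The Dirichlet distribution with parameter $\bm\gamma$ is $\mathrm{Dir}(\bm\gamma)$, so $\mathrm{Dir}(1,\ldots,1)$ is uniform on the probability simplex. A tilde on $O$, $\Omega$ or $\Theta$ hides logarithmic factors. We have not optimized numerical constants.

\subsection{Key Definitions}
\begin{definition}[Accuracy and Sample Complexity]
A mechanism is \emph{$\alpha$-accurate} on a run if $\|\bm a_j-P(q_j)\|\le\alpha$ for all $k$ queries. The \emph{sample complexity} $n^*(k,d,\alpha)$ is the least $n$ such that, against every balanced adversary, some mechanism with $n$ observations is $\alpha$-accurate with probability at least $1/2$. The probability is over $P$, the sample, and all internal randomness.
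\end{definition}

\subsection{Supporting Results}
Sub-Gaussianity of the Dirichlet distribution is known~\cite{elder2,marchal}. We include a short proof of the form we need.

\begin{lemma}[Dirichlet Concentration]\label{lem:subg}
Let $\bm p\sim\mathrm{Dir}(\bm\gamma)$ and $\Gamma=\sum_x\gamma_x$. If the entries of $\bm h\in\R^K$ lie in an interval of length $2$, then for all $\lambda\in\R$,
\[
\E\exp\{\lambda\ip{\bm h}{\bm p-\bm\gamma/\Gamma}\}\le\exp\{\lambda^2/(2\Gamma)\}.
\]
\end{lemma}
\begin{proof}
Given $\bm p$, draw $Y_1,Y_2,\ldots$ iid from $\bm p$. The bounded martingale
\[
m_j=\E[\ip{\bm h}{\bm p}\mid Y_1,\ldots,Y_j]=\frac{\ip{\bm h}{\bm\gamma}+\sum_{i\le j}h_{Y_i}}{\Gamma+j}
\]
converges almost surely to $\ip{\bm h}{\bm p}$. Given the past, $m_j$ lies in an interval of length $2/(\Gamma+j)$. Apply Hoeffding's lemma to each increment, and use $\sum_{j\ge1}(\Gamma+j)^{-2}\le1/\Gamma$.
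\end{proof}

\begin{lemma}[Distance from Uniformity]\label{lem:ball}
If $\bm p$ is uniform on the simplex in $\R^K$, with $K\ge2$, then
\[
\E\exp\{-100(K-1)\|\bm p-\bm u\|_1\}\le50^{-(K-1)}.
\]
\end{lemma}
\begin{proof}
Put $m=K-1$. The first $m$ coordinates of $\bm p$ have density at most $m!$. The expectation is therefore at most $m!\int_{\R^m}e^{-100m\|\bm x\|_1}\,\mathrm d\bm x=m!\,(50m)^{-m}\le50^{-m}$.
\end{proof}

\section{The Prior and the Analyst}\label{sec:adversary}
Fix integers $K\ge2$ and $1\le M\le T$, and define the radius
\[
\Delta=\sqrt{T/M}\ge1.
\]
A \emph{history} of length $t\le T$ is a sequence $v=(\bm b_1,r_1,\ldots,\bm b_t,r_t)$, where $r_s\in\{\pm1\}$ and $\bm b_s=(\bm b_{s,l})_{l\in[M]}$ with $\bm b_{s,l}\in\{\pm1\}^K$. Its prefix of length $s$ is $v_s$, so that $v_0$ is empty. A history of length $T$ is \emph{full}, and $\mathcal V$ is the set of histories that are not full.

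\paragraph{The prior.}
For each $v\in\mathcal V$ and $l\in[M]$, draw $\bm p_{v,l}$ independently and uniformly from the simplex in $\R^K$. These parameters determine $P$ as follows. To generate one observation, first draw independent latent symbols $Y_{v,l}\in[K]$ with laws $\bm p_{v,l}$. Along a history $v$, define the stage score and its mean by
\begin{equation}\label{eq:score}
\phi_s=\frac1M\sum_{l=1}^M\ip{\bm b_{s,l}}{\bm e^{Y_{v_{s-1},l}}-\bm u},
\qquad
\theta_s=\frac1M\sum_{l=1}^M\ip{\bm b_{s,l}}{\bm p_{v_{s-1},l}-\bm u}.
\end{equation}
Define the cumulative score, its mean, and the \emph{baseline} by
\[
S_t=\sum_{s\le t}\phi_s,\qquad \Theta_t=\sum_{s\le t}\theta_s,\qquad C_t=2\sum_{s\le t}r_s.
\]
All three are zero at $t=0$. Since the entries of $\bm b_{s,l}$ are signs,
\begin{equation}\label{eq:increments}
|\theta_s|\le2,\qquad|\phi_s-\theta_s|\le2,\qquad \mathrm{Var}(\phi_s)\le1/M,
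\end{equation}
where the variance is over the latent symbols.

Call the draw \emph{active} at a history $v$ of length $t$ if
\begin{equation}\label{eq:active}
|S_s-C_s|\le6\Delta\qquad\text{for all }s\le t.
\end{equation}
The observation is the table $\xi=(\xi_v)_{v\in\mathcal V}$ with entries
\[
\xi_v=\begin{cases}(Y_{v,1},\ldots,Y_{v,M})&\text{if the draw is active at }v,\\ \bot&\text{otherwise.}\end{cases}
\]
We let $P$ be the law of $\xi$. A draw that is active at $v$ is active at every prefix of $v$. Hence the entries of $\xi$ at the proper prefixes of $v$ determine whether $\xi_v=\bot$.

\paragraph{The analyst.}
For $v\in\mathcal V$ of length $t-1$ and a choice $\bm b$ of $\bm b_t$, define the queries
\begin{align*}
q_v(\xi)&=\ind\{\xi_v\ne\bot\}\,M^{-1/2}\big(\bm e^{Y_{v,l}}-\bm u\big)_{l\in[M]},\\
q_{v,\bm b}(\xi)&=\ind\{\xi_v\ne\bot\}\,\sgn(S_t-C_{t-1}).
\end{align*}
Both are functions of $\xi$ that do not involve the parameters, and both have norm at most $1$. The first takes values in a fixed subspace of $\R^{KM}$ of dimension $(K-1)M$. We count it as a query of that dimension and regard its answer as a vector in that subspace. The analyst is Algorithm~\ref{alg:analyst}. It asks $2T$ queries and satisfies Assumption~\ref{as:balanced}.

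\begin{algorithm}[h]
\caption{The analyst}\label{alg:analyst}
\begin{algorithmic}[1]
\REQUIRE Integers $K$, $M$, $T$.
\FOR{$t=1,\ldots,T$}
\STATE (\textbf{MU}) Ask $q_{v_{t-1}}$, receive $\bm a$, and set $\bm b_t=\sgn(\bm a)$.
\STATE (\textbf{CE}) Ask $q_{v_{t-1},\bm b_t}$, receive $a$, and set $r_t=\sgn(a)$.
\STATE Move the baseline to $C_t=C_{t-1}+2r_t$, and set $v_t=(v_{t-1},\bm b_t,r_t)$.
\ENDFOR
\end{algorithmic}
\end{algorithm}

Our proofs use only one consequence of accuracy, namely that each choice of signs is nearly the best one for the true mean.

\begin{definition}[Greedy History]\label{def:greedy}
A full history $v$ is \emph{$\beta$-greedy} for $P$ if, for every $t\in[T]$, $\bm b\in\{\pm1\}^{KM}$ and $r\in\{\pm1\}$,
\[
\frac{\ip{P(q_{v_{t-1}})}{\bm b-\bm b_t}}{\sqrt{KM}}\le\beta
\qquad\text{and}\qquad
P(q_{v_{t-1},\bm b_t})\,(r-r_t)\le\beta.
\]
\end{definition}

On an $\alpha$-accurate run, Algorithm~\ref{alg:analyst} produces a $2\alpha$-greedy history. Indeed, $\ip{\bm a}{\bm b-\bm b_t}\le0$ and $\|\bm b-\bm b_t\|\le2\sqrt{KM}$, and the same argument applies to $r_t$.

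\subsection{Balance Condition Theorem}
The next result shows that the baseline follows the unknown mean score.

\begin{theorem}[Balance Condition]\label{thm:balance}
Fix any values of the parameters, and let $v$ be $\beta$-greedy for $P$ with $\beta<1$. Then, for every $t\in[T]$,
\begin{enumerate}
\item[(i)] $|\Theta_t-C_t|\le4\Delta$;
\item[(ii)] $P(\xi_{v_{t-1}}\ne\bot)\ge3/4$;
\item[(iii)] $\displaystyle\theta_t\ge\frac1M\sum_{l=1}^M\|\bm p_{v_{t-1},l}-\bm u\|_1-\frac43\sqrt K\beta$.
\end{enumerate}
\end{theorem}

Two observations may help before the proof.
\begin{enumerate}
\item[(a)] Estimating each $\theta_s$ separately and adding the estimates could leave an error that grows linearly in $T$. Part (i) gives an error of order $\sqrt{T/M}$. The gain comes from evaluating all the terms of $S_t-C_{t-1}$ on the same observation.
\item[(b)] The theorem holds for every greedy history at once. It therefore does not matter how the mechanism chose the history.
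\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:balance}}
\begin{proof}
Along the fixed history $v$, the variables $\phi_1,\ldots,\phi_T$ use disjoint sets of latent symbols and are independent. By~\eqref{eq:increments} and Kolmogorov's maximal inequality, the event
\[
\mathcal G=\Big\{\max_{t\le T}|S_t-\Theta_t|<2\Delta\Big\}
\]
has probability at least $1-(T/M)/(4\Delta^2)=3/4$.

We prove (i) and (ii) by induction. Suppose that $|\Theta_s-C_s|\le4\Delta$ for all $s<t$, which is true when $t=1$. On $\mathcal G$ we then have $|S_s-C_s|\le6\Delta$ for all $s<t$. So the draw is active at $v_{t-1}$, and (ii) follows.

Let $D=\Theta_t-C_{t-1}$, so that $\Theta_t-C_t=D-2r_t$. If $|D|<2\Delta$, then $|\Theta_t-C_t|\le2\Delta+2\le4\Delta$. Suppose instead that $|D|\ge2\Delta$. On $\mathcal G$, the difference $S_t-C_{t-1}=(S_t-\Theta_t)+D$ has the sign of $D$, and therefore
\[
\sgn(D)\,P(q_{v_{t-1},\bm b_t})\ge\tfrac34-\tfrac14=\tfrac12.
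\]
Since $\beta<1$, Definition~\ref{def:greedy} forces $r_t=\sgn(D)$. Using $|D|\ge2$ and $|\theta_t|\le2$, we obtain
\[
|\Theta_t-C_t|=|D|-2\le|\Theta_{t-1}-C_{t-1}|\le4\Delta.
\]
This proves (i).

For (iii), let $\pi=P(\xi_{v_{t-1}}\ne\bot)$. Activity at $v_{t-1}$ is independent of the latent symbols at $v_{t-1}$, so
\[
\frac{\ip{P(q_{v_{t-1}})}{\bm b}}{\sqrt{KM}}=\frac{\pi}{\sqrt K}\cdot\frac1M\sum_{l=1}^M\ip{\bm b_l}{\bm p_{v_{t-1},l}-\bm u}.
\]
The last average equals $\theta_t$ at $\bm b=\bm b_t$. Its maximum over $\bm b$ is $\frac1M\sum_l\|\bm p_{v_{t-1},l}-\bm u\|_1$. Definition~\ref{def:greedy} and $\pi\ge3/4$ now give (iii).
\end{proof}

\section{Exhaustion of the Sample}\label{sec:exhaust}
We now show that a greedy history cannot be found from few observations.

\subsection{Main Result}
\begin{theorem}[Exhaustion]\label{thm:exhaust}
Let
\[
n_0=\frac{K\sqrt{MT}}{3600}=\frac{KT}{3600\,\Delta},\qquad\beta\le\frac1{400\sqrt K}.
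\]
Draw $P$ from the prior of Section~\ref{sec:adversary}, and draw $n\le n_0$ observations from $P$. Let $V$ be any full history computed from these observations and from independent randomness. Then
\[
\Prob(V\text{ is $\beta$-greedy for }P)\le2^{-T}+e^{-n_0/100}.
\]
\end{theorem}

\begin{enumerate}
\item[(a)] The rule that computes $V$ may inspect every entry of every observation before it makes any choice. In particular, it may search for histories on which its sample looks unusually informative.
\item[(b)] The proof compares a requirement with a budget. On a greedy history, the scores of the sampled observations must exceed their means by a total of order $KT$. Each observation can supply only $O(\Delta)$ of this excess before its entries go blank.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:exhaust}}
We use two lemmas. The first says that no history avoids parameters that are far from uniform.

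\begin{lemma}\label{lem:signal}
With probability at least $1-2^{-T}$ under the prior, every full history $v$ satisfies
\begin{equation}\label{eq:signal}
\sum_{t=1}^T\frac1M\sum_{l=1}^M\|\bm p_{v_{t-1},l}-\bm u\|_1\ge\frac T{100}.
\end{equation}
\end{lemma}
\begin{proof} See Appendix~\ref{app:signal}.\end{proof}

For the second lemma, evaluate all scores along $V$. Let $\mathcal A_t$ be the set of indices $i\in[n]$ whose observation is active at $V_{t-1}$. For $i\in\mathcal A_t$, let $\phi_t^i$ and $S_t^i$ be the scores of observation $i$. Define
\begin{equation}\label{eq:W}
W=\sum_{t=1}^T\sum_{i\in\mathcal A_t}(\phi_t^i-\theta_t)-K\Theta_T.
\end{equation}

\begin{lemma}\label{lem:posterior}
For every $z>0$, $\ \Prob(W\le-z)\le\exp\big\{-z^2/\big(2(n+K)\Delta^2\big)\big\}$.
\end{lemma}
\begin{proof} See Appendix~\ref{app:posterior}.\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exhaust}]
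Suppose that $V$ is $\beta$-greedy and satisfies~\eqref{eq:signal}. Theorem~\ref{thm:balance}(iii) gives
\[
\Theta_T\ge\frac T{100}-\frac43\sqrt K\beta T\ge\frac T{150}.
\]
The sets $\mathcal A_t$ decrease with $t$, and $\mathcal A_1=[n]$. Let $\tau_i$ be the last $t\le T$ with $i\in\mathcal A_t$. The contribution of observation $i$ to the double sum in~\eqref{eq:W} is
\begin{align*}
S^i_{\tau_i}-\Theta_{\tau_i}
&=(S^i_{\tau_i-1}-C_{\tau_i-1})+(C_{\tau_i-1}-\Theta_{\tau_i-1})+(\phi^i_{\tau_i}-\theta_{\tau_i})\\
&\le6\Delta+4\Delta+2\le12\Delta,
\end{align*}
by~\eqref{eq:active}, Theorem~\ref{thm:balance}(i) and~\eqref{eq:increments}. Since $n\le n_0$, it follows that
\[
W\le12n\Delta-\frac{KT}{150}\le-\frac{KT}{300}.
\]
Next, $T/\Delta=\sqrt{MT}\ge1$ implies $n+K\le2KT/\Delta$. By Lemma~\ref{lem:posterior},
\[
\Prob\Big(W\le-\frac{KT}{300}\Big)\le\exp\Big\{-\frac{KT}{360000\,\Delta}\Big\}=e^{-n_0/100}.
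\]
Adding the probability that Lemma~\ref{lem:signal} fails completes the proof.
\end{proof}

\section{Complexity}\label{sec:complexity}
We apply Theorem~\ref{thm:exhaust} twice. The first application uses Algorithm~\ref{alg:analyst} directly. The second makes gradient descent carry out the same interaction.

\subsection{Scalar and Vector Queries}
\begin{theorem}[Sample Complexity]\label{thm:queries}
There is an absolute constant $c>0$ with the following property. For all $k\ge2$, $d\ge1$ and $0<\alpha\le1/1200$, there are a prior and a deterministic analyst, asking at most $k$ queries of dimension $d$, such that every mechanism with
\[
n\le c\,\min\Big\{\frac{\sqrt{kd}}{\alpha},\ \frac k{\alpha^2}\Big\}
\]
observations is $\alpha$-accurate with probability at most $3e^{-c\sqrt k}$.
\end{theorem}

Combine this with the upper bound of~\cite{bassily} and with (no-CRN). For all $k$ above an absolute constant and $\alpha\le1/1200$, we get
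\[
n^*(k,1,\alpha)=\widetilde\Theta(\sqrt k)\quad\text{for fixed }\alpha,
\qquad
\sup_dn^*(k,d,\alpha)=\widetilde\Theta(k/\alpha^2).
\]
The first statement answers Q.1, and the second answers Q.2 for general analysts.

\subsection{Proof of Theorem~\ref{thm:queries}}
\begin{proof}
Let $T=\lfloor k/2\rfloor$ and $K_0=\lfloor(800\alpha)^{-2}\rfloor$. Then $K_0\ge2$ and $K_0\ge\frac12(800\alpha)^{-2}$. Queries of dimension less than $d$ are padded with zeros.

\emph{Case $d\ge K_0-1$.} Take $K=K_0$ and $M=\min\{T,\lfloor d/(K-1)\rfloor\}$. The queries of Algorithm~\ref{alg:analyst} have dimension at most $d$. An $\alpha$-accurate run produces a $2\alpha$-greedy history, and $2\alpha\le1/(400\sqrt K)$. This history is computed from the sample and the mechanism's randomness, so Theorem~\ref{thm:exhaust} applies. Finally, $M\ge\min\{T,d/(2K)\}$ gives
\[
3600\,n_0=K\sqrt{MT}\ge\min\big\{KT,\sqrt{KdT/2}\big\},
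\]
which is at least a constant multiple of $\min\{k/\alpha^2,\sqrt{kd}/\alpha\}$.

\emph{Case $d<K_0-1$.} Take $K=d+1$, $M=1$ and $\rho=800\alpha\sqrt K\le1$. Add a null element to $\Xi$, on which all queries vanish. Let $P'$ draw from $P$ with probability $\rho$ and return the null element otherwise. Then $P'(q)=\rho P(q)$ for every query $q$. Dividing the answers by $\rho$ does not change their signs, so a run that is $\alpha$-accurate for $P'$ produces a history that is $(2\alpha/\rho)$-greedy for $P$. Here $2\alpha/\rho=1/(400\sqrt K)$.

If $n\le n_0/(2\rho)$, the Chernoff bound shows that at most $n_0$ observations are non-null, except with probability $e^{-n_0/6}$. Conditionally on the positions of the null observations, the others are iid from $P$, and Theorem~\ref{thm:exhaust} applies. The threshold $n_0/(2\rho)$ is at least a constant multiple of $\sqrt{kd}/\alpha$.

In both cases the probability of an accurate run is at most $2^{-T}+2e^{-n_0/100}$. Since $n_0\ge\sqrt T/1800$ and $T\ge k/3$, this is at most $3e^{-c\sqrt k}$ for a suitable $c$.
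\end{proof}

\subsection{Gradient Descent}
Let $F(\cdot,\xi)$ be convex and $1$-Lipschitz, and let $\bm G(\bm x,\xi)\in\partial F(\bm x,\xi)$ be a stochastic first-order oracle. \emph{Gradient descent} with step size $\eta$ is the analyst that starts from $\bm x_0=\bm 0$, asks the query $\bm G(\bm x_j,\cdot)$, receives $\bm a_j$, and sets
\[
\bm x_{j+1}=\bm x_j-\eta\bm a_j,\qquad j=0,\ldots,k-1.
\]
The mechanism knows $F$, $\bm G$ and $\eta$. Accuracy is measured against the mean of the specified subgradient $\bm G$.

\begin{theorem}[Gradient Descent]\label{thm:gd}
There is an absolute constant $c>0$ with the following property. For all $k\ge4$, $0<\alpha\le1/120000$ and $\eta\in(0,1]$, there are a prior and a pair $(F,\bm G)$ as above such that every mechanism with $n\le ck/\alpha^2$ observations is $\alpha$-accurate against gradient descent with probability at most $2e^{-ck}$. The same holds if the iterates are projected onto the unit ball.
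\end{theorem}

With the usual choices $\eta=\alpha$ and $k=\lceil\alpha^{-2}\rceil$, the bound is $\Omega(\alpha^{-4})$. Thus (no-CRN) is optimal up to a logarithmic factor, which completes the answer to Q.2. The theorem concerns the accuracy of the gradient estimates. Minimizing the expected loss needs only $O(\alpha^{-2})$ observations.

\subsection{Proof of Theorem~\ref{thm:gd}}
\begin{proof}
Use the prior of Section~\ref{sec:adversary} with $M=T=\lfloor k/4\rfloor$ and $K=\lfloor(80000\alpha)^{-2}\rfloor\ge2$. Put $\delta=5\alpha$, so that $\delta\le1/20$.

\emph{A tree of states.} A \emph{query state} $w$ is a history $v\in\mathcal V$ or a pair $(v,\bm b)$, and it carries the query $q_w$. Its \emph{actions} are the unit vectors $\bm\psi=\bm b/\sqrt{KM}$ in the first case, and the signs $\bm\psi=r$ in the second. The children of $w$ are the \emph{action states} $(w,\bm\psi)$. Each action state has the next query state of Algorithm~\ref{alg:analyst} as its only child, unless it ends the interaction. The root is the empty history. A path from the root to a leaf has $4T$ states and specifies a full history. That history is $\beta$-greedy exactly when each action on the path maximizes $\ip{P(q_w)}{\bm\psi}$ to within $\beta$.

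\emph{The loss.} Write $\bm y=(\bm y',\bm y'')$. The part $\bm y'$ has one coordinate for each state. The part $\bm y''$ has a separate block for each query state $w$, with the same shape as $q_w$. In the block of $w$, set
\[
\bm z_w(\xi)=\tfrac12q_w(\xi),\qquad\bm z_{(w,\bm\psi)}(\xi)=-\tfrac12\bm\psi,
\]
and extend these vectors by zero to the other blocks. For a state $s$ with parent $s^-$, define
\[
\bm g_s(\xi)=\big(2\bm e^s-\bm e^{s^-},\,\bm z_s(\xi)\big),\qquad
\ell_s(\bm y,\xi)=-\ip{\bm g_s(\xi)}{\bm y}+\tfrac12\ind\{s\text{ is the root}\},
\]
where $\bm e^{s^-}=\bm 0$ for the root. Let $h_R$ be the Huber function, equal to $\|\cdot\|^2/2$ on the ball of radius $R$ and to $R\|\cdot\|-R^2/2$ outside it. Put
\[
\Phi(\bm y,\xi)=\tfrac12h_3(\bm y')+h_1(\bm y'')+\max_s\ell_s(\bm y,\xi),\qquad
F(\bm x,\xi)=\frac\eta{25}\,\Phi\Big(\frac{5\bm x}\eta,\xi\Big).
\]
The function $\Phi$ is convex, with Lipschitz constant at most $\frac32+1+\sqrt{21}/2<5$. Hence $F$ is convex and $1$-Lipschitz. Fix an order on the states, and call the first maximizer $s$ of $\ell_s(\bm y,\xi)$ the \emph{selected} state. With $\bm y=5\bm x/\eta$, define the subgradient
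\[
\bm G(\bm x,\xi)=\tfrac15\Big[\big(\tfrac12\nabla h_3(\bm y'),\,\nabla h_1(\bm y'')\big)-\bm g_s(\xi)\Big].
\]

\emph{One step.} The iterates $\bm y_j=5\bm x_j/\eta$ satisfy $\bm y_{j+1}=\bm y_j-5\bm a_j$. Suppose that $\|\bm y'_j\|\le3$ and $\|\bm y''_j\|\le1$, that the same state $s$ is selected for every $\xi$, and that $\bm a_j$ is accurate. Then
\begin{equation}\label{eq:step}
\bm y_{j+1}=\big(\tfrac12\bm y'_j+2\bm e^s-\bm e^{s^-},\ P(\bm z_s)\big)+\bm\zeta_j,\qquad\|\bm\zeta_j\|\le\delta.
\end{equation}

\emph{The invariant.} Consider an accurate run. We claim that there is a path $s_0,\ldots,s_{4T-1}$ from the root such that $s_j$ is selected at $\bm y_j$ for every $\xi$, and
\begin{equation}\label{eq:invariant}
\|\bm y'_{j+1}-2\bm e^{s_j}\|\le2\delta,\qquad\|\bm y''_{j+1}-P(\bm z_{s_j})\|\le\delta.
\end{equation}
At $\bm y_0=\bm 0$ the root is the only maximizer, so~\eqref{eq:step} gives the claim for $j=0$. Assume it for some $j<4T-1$. Since $\|\bm z_s\|\le1/2$ and $2\sqrt5\,\delta+\delta/2\le5\delta$, every state $s$ satisfies
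\begin{equation}\label{eq:values}
-\ip{\bm g_s(\xi)}{\bm y_{j+1}}=2\,\ind\{s^-=s_j\}-4\,\ind\{s=s_j\}-\ip{\bm z_s(\xi)}{P(\bm z_{s_j})}+\omega_s(\xi),
\end{equation}
with $|\omega_s(\xi)|\le5\delta$. So $\ell_s\ge2-\frac14-5\delta\ge\frac32$ for the children of $s_j$, while $\ell_s\le\frac14+5\delta+\frac12\le1$ for all other states. The selected state is therefore a child of $s_j$.

If $s_j$ is an action state, it has only one child. If it is a query state, the functions $\ell_s$ of its children do not depend on $\xi$. In either case the same child $s_{j+1}$ is selected for every $\xi$. By~\eqref{eq:invariant}, $\|\bm y'_{j+1}\|\le3$ and $\|\bm y''_{j+1}\|\le1$, so~\eqref{eq:step} applies. It gives
\[
\|\bm y'_{j+2}-2\bm e^{s_{j+1}}\|\le\tfrac12\|\bm y'_{j+1}-2\bm e^{s_j}\|+\delta\le2\delta,
\]
together with the second bound in~\eqref{eq:invariant}. This proves the claim. These iterates have $\|\bm x_j\|\le\eta\sqrt{10}/5<1$, so a projection onto the unit ball would leave them unchanged.

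\emph{Conclusion.} When $s_j=w$ is a query state,~\eqref{eq:values} shows that the value of its child $(w,\bm\psi)$ is within $5\delta$ of $2+\frac14\ip{P(q_w)}{\bm\psi}$. The selected action thus maximizes $\ip{P(q_w)}{\bm\psi}$ to within $40\delta=200\alpha\le1/(400\sqrt K)$.

On any run, accurate or not, define a path by starting at the root and moving from $s_j$ to the first child that maximizes $\ell_s(\bm y_{j+1},\cdot)$. At an action state, simply move to the only child. This rule uses the iterates alone, so the resulting history is computed from the sample and the mechanism's randomness. On an accurate run it is the path above, and the history is $1/(400\sqrt K)$-greedy. Theorem~\ref{thm:exhaust}, with $n_0=KT/3600$, completes the proof.
\end{proof}

\section{CONCLUDING REMARKS}
We close with three remarks.

First, neither secret knowledge nor computational hardness is needed to limit the reuse of data. An analyst with no private information can make the observations test themselves, provided that it spends half of its queries maintaining the baseline for that test.

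Second, our observations are long. In Theorem~\ref{thm:queries} each has $2^{O(kd)}$ entries, and the loss in Theorem~\ref{thm:gd} has exponentially many variables. The model places no limit on these sizes, but we do not know whether the bounds persist when they are polynomial.

Third, two finer questions are not settled here. For scalar queries, our bound scales as $1/\alpha$ while the upper bound of~\cite{bassily} scales as $1/\alpha^2$. Also, the loss in Theorem~\ref{thm:gd} is nonsmooth, and the proof uses a specified subgradient. Regular sample paths make CRN much more effective in~\cite{ha}, and it would be interesting to know how much regularity makes reuse across iterations safe.

\appendix
\section{Proofs of Supporting Lemmas for Exhaustion}

\subsection{Proof of Lemma~\ref{lem:signal}}\label{app:signal}
\begin{proof}
Let $m=(K-1)MT$. A fixed full history involves $MT$ independent uniform parameters. By Markov's inequality and Lemma~\ref{lem:ball},
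\[
\Prob\Big(\sum_{t,l}\|\bm p_{v_{t-1},l}-\bm u\|_1<\frac{MT}{100}\Big)
\le e^m\,\E\exp\Big\{-100(K-1)\sum_{t,l}\|\bm p_{v_{t-1},l}-\bm u\|_1\Big\}
\le\Big(\frac e{50}\Big)^m.
\]
There are $2^{(KM+1)T}\le8^m$ full histories, because $KM+1\le3(K-1)M$. A union bound gives a failure probability of at most $(8e/50)^m\le2^{-m}\le2^{-T}$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:posterior}}\label{app:posterior}
\begin{proof}
Reveal the entries of one observation in order of increasing history length. The earlier entries determine whether $\xi_v=\bot$, by a rule that does not involve the parameters. If $\xi_v\ne\bot$, the entry consists of fresh symbols with laws $\bm p_{v,l}$. Hence the likelihood of any table that can occur is
\[
\prod_{v:\,\xi_v\ne\bot}\ \prod_{l=1}^M\bm p_{v,l}(\xi_{v,l}).
\]
Let $\mathcal F$ be generated by the sample and the independent randomness. Given $\mathcal F$, the vectors $\bm p_{v,l}$ are therefore independent and Dirichlet distributed. The $x$-th Dirichlet parameter of $\bm p_{v,l}$ is one plus the number of sampled observations that are active at $v$ and show the symbol $x$ in position $(v,l)$.

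The history $V$ and the sets $\mathcal A_t$ are $\mathcal F$-measurable. Put $n_t=|\mathcal A_t|$, and let $\bm h_{t,l}$ be $\bm b_{t,l}$ with its average entry subtracted from each entry. The entries of $\bm h_{t,l}$ sum to zero and lie in an interval of length $2$. By~\eqref{eq:score},
\[
\theta_t=\frac1M\sum_{l=1}^M\ip{\bm h_{t,l}}{\bm p_{V_{t-1},l}},
\]
and $\phi_t^i$ is the same expression with each $\bm p_{V_{t-1},l}$ replaced by the unit vector of the observed symbol. The posterior parameters of $\bm p_{V_{t-1},l}$ sum to $n_t+K$. Their all-ones part is orthogonal to $\bm h_{t,l}$, so
\begin{equation}\label{eq:posterior}
\E[\theta_t\mid\mathcal F]=\frac1{n_t+K}\sum_{i\in\mathcal A_t}\phi_t^i.
\end{equation}
Substituting in~\eqref{eq:W} yields
\[
W=\sum_{t=1}^T(n_t+K)\big(\E[\theta_t\mid\mathcal F]-\theta_t\big)
=\sum_{t=1}^T\sum_{l=1}^M\frac{n_t+K}M\,\big\langle\bm h_{t,l},\ \E[\bm p_{V_{t-1},l}\mid\mathcal F]-\bm p_{V_{t-1},l}\big\rangle.
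\]
The $MT$ summands are conditionally independent. Lemma~\ref{lem:subg} gives, for every $\lambda\in\R$,
\[
\E[e^{\lambda W}\mid\mathcal F]\le\exp\Big\{\frac{\lambda^2}2\sum_{t=1}^T\frac{n_t+K}M\Big\}\le\exp\Big\{\frac{\lambda^2}2(n+K)\Delta^2\Big\}.
\]
The Chernoff bound completes the proof.
\end{proof}

\end{document}
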